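# Sampling discretization of the uniform norm with the Kabatiansky–Levenshtein exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kashin, Konyagin and Temlyakov proved that the uniform norm on an $N$-dimensional real space of continuous functions is determined, within a factor 2, by the values at $9^N$ points. A theorem of Barvinok gives about $1.766^N$ points. We prove that $1.321^N$ points suffice for large $N$. For every distortion $\tau>1$, our base of the exponential is smaller than Barvinok's, equals the Kabatiansky–Levenshtein base for spherical codes, and is within a factor $e/2$ of optimal. The proof rests on a general discretization theorem whose constant depends on how dimensions grow under multiplication by the given space. The same theorem shows that every compact subset of $\mathbb C^d$ admits optimal polynomial meshes.

## 1. Introduction

Throughout, $\Omega$ is a nonempty compact metric space, $\mathbb F$ is $\mathbb R$ or $\mathbb C$, and $\|f\|_S=\sup_{x\in S}|f(x)|$, with $\|f\|_\emptyset=0$. Logarithms are natural, and $T_k$ is the Chebyshev polynomial of degree $k$.

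Let $m_{\mathbb F}(N,\tau)$ be the least $m$ with the following property. For every $\Omega$ and every subspace $X\subset C(\Omega;\mathbb F)$ of dimension at most $N$, there is a set $Z\subset\Omega$ with $|Z|\le m$ and
$$\|f\|_\Omega\le\tau\|f\|_Z\qquad(f\in X).$$
We call such a $Z$ a *norming set with constant $\tau$*.

### Previous results

Kashin, Konyagin and Temlyakov [KKT, Theorem 1.3] proved $m_{\mathbb R}(N,2)\le 9^N$. They also looked for characteristics of a subspace that govern the number of points it needs.

The best bound we know for general $\tau$ is due to Barvinok [Ba, Theorem 1.1]. It is stated for convex bodies, and its proof gives
$$m_{\mathbb R}(N,\tau)\le4\binom{N+k}{k}\quad\text{whenever}\quad T_k(\tau)\ge3\binom{N+k}{k}^{1/2}.\tag{1}$$
For fixed $\tau$ this is $B_0(\tau)^{N+o(N)}$, where $B_0(2)\approx1.766$. Milo [Mi] recently gave another proof of the resulting estimate $\log m=O(N\tau^{-2}\log\tau)$ for $2<\tau<\sqrt{N/\log N}$.

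For small $\varepsilon$, Naszódi, Nazarov and Ryabogin [NNR] obtained the bound $e^{O(N)}\varepsilon^{-(N-1)/2}$ at $\tau=1+\varepsilon$. At the other end, Krieg, Pozharska, M. Ullrich and T. Ullrich [KPUU] showed that $2N$ points give $\tau=O(\sqrt N)$.

### The main result

For $\tau>1$ put
$$\alpha=\frac12\left(\frac{\tau}{\sqrt{\tau^2-1}}-1\right),\qquad B(\tau)=\frac{(1+\alpha)^{1+\alpha}}{\alpha^{\alpha}}.$$

**Theorem 1.** *For all $N\ge1$ and $\tau>1$,*
$$m_{\mathbb R}(N,\tau)\le\min\Big\{3\,B(\tau)^{(\sqrt N+4\tau)^2},\ \ 23\,(2\tau)^6e^{3\sqrt N}B(\tau)^N\Big\},$$
*and $m_{\mathbb C}(N,\tau)\le m_{\mathbb R}(2N,\tau)$. In particular, since $B(2)\approx1.3208$, for all large $N$*
$$m_{\mathbb R}(N,2)\le1.321^N,\qquad m_{\mathbb C}(N,2)\le1.745^N.$$

Applied to linear functions on an origin-symmetric convex body $K\subset\mathbb R^N$, the theorem gives a polytope $P=\operatorname{conv}(Z\cup-Z)$ with $P\subset K\subset\tau P$. So it also improves Barvinok's theorem in its original form.

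We have $B(\tau)<B_0(\tau)$ for every $\tau>1$. The table compares the bases; its entries are derived in Section 6.

| | base at $\tau=2$ | base as $\tau=1+\varepsilon\to1$ | log of base as $\tau\to\infty$ |
|---|---|---|---|
| Barvinok | $\approx1.766$ | $\sim e\log(1/\varepsilon)/\sqrt{32\varepsilon}$ | $\sim e\log\tau/(2\tau^2)$ |
| **Theorem 1** | $\approx1.321$ | $\sim e/\sqrt{8\varepsilon}$ | $\sim\log\tau/(2\tau^2)$ |
| Lower bound | $\approx1.155$ | $\sim1/\sqrt{2\varepsilon}$ | $\sim1/(2\tau^2)$ |

The number $B(\tau)$ is exactly the base in the Kabatiansky–Levenshtein bound [KL] for spherical codes with minimal angle $\arccos(1/\tau)$. Moreover, $m_{\mathbb R}(N,2)$ is at least the largest number of unit vectors in $\mathbb R^N$ with all $|\langle x_i,x_j\rangle|<1/2$ for $i\ne j$. The best explicit bound we know for that number has base $2^{0.396602}\approx1.3164$. It comes from a 2026 result of OpenAI, as evaluated in [La]. Thus replacing $1.321$ by $1.316$ in Theorem 1 would improve the bound for these spherical codes.

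We do not determine the optimal base or close the factor $\log\tau$ in the last column. Also, for fixed $N$ and $\varepsilon\to0$, the power $(N-1)/2$ in [NNR] is better than our $N/2$.

### A general discretization theorem

For a function space $V$, write $V|_S$ for the space of its restrictions to $S$.

**Theorem 2.** *Let $X,U,W\subset C(\Omega;\mathbb F)$ be finite-dimensional subspaces, with $U\neq\{0\}$ and $fu\in W$ for all $f\in X$, $u\in U$. Suppose that $\beta\ge1$ and*
$$\dim W|_S\le\beta\dim U|_S\quad\text{for every finite }S\subset\Omega.\tag{2}$$
*Let $\Omega_U$ be the closure of $\{x:u(x)\ne0\text{ for some }u\in U\}$. Then for all positive integers $m\ge D\ge\dim W$ there is $Z\subset\Omega$ with $|Z|\le m$ and*
$$\|f\|_{\Omega_U}^2\le\frac{\beta(m+1)-D}{m+1-D}\,\|f\|_Z^2\qquad(f\in X).\tag{3}$$

For example, $2\dim W$ points give the constant $\sqrt{2\beta}$. Barvinok's argument pays a factor of order $\sqrt{\dim W}$, whereas (3) pays only for a ratio of dimensions. Section 6 gives an example with $\dim U>1$ in which the constant in (3) is exactly optimal.

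### Two further consequences

For a compact set $K\subset\mathbb C^d$, let $\mathcal P_n(K)$ be the space of restrictions to $K$ of complex polynomials of degree at most $n$. An *optimal polynomial mesh* is a sequence of norming sets for $\mathcal P_n(K)$ with bounded constants and $O(n^d)$ points.

Kroó [Kr] conjectured that such meshes exist on all convex bodies, and Dai and Prymak [DP] proved this. Recent work treats uniformly perfect subsets of $\mathbb R$ [PV] and quasicircles [PPV]. For arbitrary compact sets the best bound was $O((n\log n)^d)$ [BBCL], even for $d=1$. We remove the logarithm with no assumption on $K$.

**Theorem 3.** *Let $K\subset\mathbb C^d$ be any nonempty compact set, and let $n\ge1$.*

1. *For every $\delta>0$, the space $\mathcal P_n(K)$ has a norming set of at most $(1+\delta)^{d+1}\dim\mathcal P_n(K)$ points with constant $(1+1/\delta)^{(d+1)/2}$.*
2. *If $d=1$, then for every integer $m>n$ it has a norming set of at most $m$ points with constant $(m+n)/(m-n)$.*
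3. *If $K\subset\mathbb R^d$ and $0<\varepsilon\le1$, it has a norming set of at most $2(22n/\sqrt\varepsilon)^d$ points with constant $1+\varepsilon$.*

Theorem 2 also gives a simple algebraic characteristic of the kind sought in [KKT]. Write $XV$ for the linear span of the products $fv$ with $f\in X$, $v\in V$.

**Corollary 4.** *Let $X,V\subset C(\Omega;\mathbb F)$ be nonzero finite-dimensional spaces. Suppose that every nonzero element of $V$ has a nowhere dense zero set. Then $X$ has a norming set of at most $2\dim XV$ points with constant $\sqrt{2\dim XV/\dim V}$.*

For instance, suppose that $\Omega$ is the closure of a bounded connected open set on which the elements of $X$ are real-analytic. If $\dim XX\le A\dim X$, then $2A\dim X$ points give the constant $\sqrt{2A}$.

**Sources of the ideas.** Choosing points by maximizing one determinant goes back to Fekete and to Kiefer and Wolfowitz [KW]. The use of Chebyshev polynomials is Barvinok's. For trigonometric polynomials, ratios of sumset sizes appear in the proof of [KKT, Theorem 3.1]. The new step here is to maximize a *quotient* of two Gram determinants over sparse weights.

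## 2. Proof of Theorem 2

### Gram determinants

Let $V$ be a nonzero space of functions on a finite set $E$. Fix a basis of $V$, and let $\varphi(x)$ be the column vector of its values at $x$. For a weight $v\in(0,\infty)^E$ define
$$G(v)=\sum_{x\in E}v_x\varphi(x)\varphi(x)^*,\qquad\Delta_V(v)=\det G(v)>0,$$
$$K_V(v;x)=\varphi(x)^*G(v)^{-1}\varphi(x)=\max_{0\ne g\in V}\frac{|g(x)|^2}{\sum_yv_y|g(y)|^2}.$$
The last equality follows from the Cauchy–Schwarz inequality.

Let $e_x$ be the indicator of the point $x$. The rank-one determinant formula and the identity $\operatorname{tr}(G^{-1}G)=\dim V$ give
$$\Delta_V(v+te_x)=\Delta_V(v)\big(1+tK_V(v;x)\big)\qquad(t>-v_x),\tag{4}$$
$$\sum_{x\in E}v_xK_V(v;x)=\dim V.\tag{5}$$

**Lemma 5.** *For $v\in[1,\infty)^E$ put $S_s=\{x:v_x>e^s\}$. Then*
$$\log\Delta_V(v)=\int_0^\infty\dim V|_{S_s}\,ds+O(1),$$
*where the error is bounded independently of $v$.*

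*Proof.* By the Cauchy–Binet formula, $\Delta_V(v)=\sum_Ic_I\prod_{x\in I}v_x$. Here $I$ runs over the subsets of $E$ for which $(\varphi(x))_{x\in I}$ is a basis of $\mathbb F^{\dim V}$, and the constants $c_I$ are positive. Hence
$$\log\Delta_V(v)=\max_I\sum_{x\in I}\log v_x+O(1)=\max_I\int_0^\infty|I\cap S_s|\,ds+O(1).$$
We always have $|I\cap S_s|\le\dim\operatorname{span}\{\varphi(x):x\in S_s\}=\dim V|_{S_s}$. Equality holds for all $s$ at once if the basis $I$ is chosen greedily, in order of decreasing $v_x$. ∎

### The finite case

Let $E\subset\Omega$ be a finite set containing no common zero of $U$. Fix $\gamma>\beta$ and put
$$L=\frac{\gamma(m+1)-D}{m+1-D}.$$
Note that $L>\gamma>1$. We claim that there is $Z\subset E$ with $|Z|\le m$ and
$$\|f\|_E^2\le L\|f\|_Z^2\qquad(f\in X).\tag{6}$$

Replace $X,U,W$ by their restrictions to $E$. We may assume $X\ne\{0\}$, and then $W\ne\{0\}$. For $w\in[0,\infty)^E$ define
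$$F(w)=\log\Delta_W(1+w)-\gamma\log\Delta_U(2L+w),$$
where the constants $1$ and $2L$ are added to every coordinate.

**Step 1: maximizers exist.** Let $S_s=\{x:1+w_x>e^s\}$. If $S_s$ is nonempty, then $\dim U|_{S_s}\ge1$, so (2) gives
$$\dim W|_{S_s}-\gamma\dim U|_{S_s}\le-(\gamma-\beta).$$
Since $\Delta_U(2L+w)\ge\Delta_U(1+w)$, Lemma 5 yields
$$F(w)\le-(\gamma-\beta)\log\big(1+\max_xw_x\big)+O(1).$$
So the continuous function $F$ attains a maximum on every nonempty closed subset of $[0,\infty)^E$.

Let $w$ maximize $F$ among the weights with at most $m$ nonzero coordinates, and let $Z$ be its support. Suppose that (6) fails for this $Z$. We will add one point and then remove one point so that $F$ increases.

**Step 2: adding a point.** Take an $f$ violating (6) and divide it by $\max\{\|f\|_Z,\|f\|_E/\sqrt{2L}\}$. Then
$$\|f\|_Z\le1,\qquad L<\|f\|_E^2\le2L.$$
Consequently
$$(1+w_y)|f(y)|^2\le2L+w_y\qquad(y\in E).\tag{7}$$

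Choose $x\in E$ with $|f(x)|^2>L$, and put $\kappa=K_U(2L+w;x)>0$. Choose $u\in U$ with $\sum_y(2L+w_y)|u(y)|^2=1$ and $|u(x)|^2=\kappa$. Then $fu\in W$, and (7) gives $\sum_y(1+w_y)|f(y)u(y)|^2\le1$. Therefore
$$K_W(1+w;x)\ge|f(x)u(x)|^2>L\kappa.$$

Let $w'$ maximize $F$ among the weights supported in $Z\cup\{x\}$. Comparing $w'$ with $w+(t/\kappa)e_x$ and using (4), we obtain
$$F(w')>F(w)+\log(1+Lt)-\gamma\log(1+t)\qquad\text{for every }t>0.\tag{8}$$
Since $L>\gamma$, taking $t$ small shows that $F(w')>F(w)$. By the choice of $w$, the weight $w'$ has exactly $m+1$ nonzero coordinates.

**Step 3: removing a point.** The partial derivative of $F$ at $w'$ vanishes in each of these $m+1$ coordinates. By (4), this says
$$K_W(1+w';y)=\gamma K_U(2L+w';y)>0\qquad(y\in\operatorname{supp}w').\tag{9}$$
By (5), $\sum_yw'_yK_W(1+w';y)\le D$. Hence some $y\in\operatorname{supp}w'$ satisfies
$$0<a:=w'_yK_W(1+w';y)\le\frac D{m+1}<1.$$
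The weight $w''=w'-w'_ye_y$ has $m$ nonzero coordinates. By (4) and (9),
$$F(w'')=F(w')+\log(1-a)-\gamma\log(1-a/\gamma).$$

Put $t=a/(\gamma-a)>0$, so that $1+t=(1-a/\gamma)^{-1}$. The function $s\mapsto(\gamma-s)/(1-s)$ increases on $[0,1)$ and equals $L$ at $s=D/(m+1)$. So $L\ge(\gamma-a)/(1-a)$, which gives $1+Lt\ge(1-a)^{-1}$. Together with (8), this yields
$$F(w'')\ge F(w')-\log(1+Lt)+\gamma\log(1+t)>F(w).$$
This contradicts the choice of $w$ and proves (6).

### Passage to the limit

Let $x_1,x_2,\dots$ be a dense sequence in $\{x:u(x)\ne0\text{ for some }u\in U\}$. Apply (6) with $E=\{x_1,\dots,x_r\}$ and $\gamma=\beta+1/r$. Write the resulting set as a tuple in $\Omega^m$, adding points if necessary. By compactness, a subsequence of these tuples converges. Let $Z$ be the set of entries of the limit.

Fix $f\in X$ and an index $i$. Letting $r\to\infty$ along the subsequence shows that $|f(x_i)|^2$ is at most the right side of (3). The points $x_i$ are dense in $\Omega_U$, so (3) follows. ∎

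## 3. Dimension growth of powers

For a function space $Y$, let $Y^i$ be the span of all products of $i$ elements of $Y$, and let $Y^0$ be the constants. The next lemma is a standard weak form of Macaulay's bound on Hilbert functions [Ma]. We include its proof.

**Lemma 6.** *If $Y$ is spanned by $q$ functions on a nonempty set, then*
$$\dim Y^i\le\frac{i+q-1}{i}\,\dim Y^{i-1}\qquad(i\ge1).$$

*Proof.* Let $y_1,\dots,y_q$ span $Y$. Call $a\in\mathbb Z_{\ge0}^q$ *standard* if the function $y^a=\prod_ly_l^{a_l}$ is not in the span of those $y^b$ with $|b|=|a|$ and $b$ lexicographically smaller than $a$. Let $A_i$ be the set of standard $a$ with $|a|=i$. Then $|A_i|=\dim Y^i$.

If $b$ is not standard, multiplying its linear relation by $y_l$ shows that $b+e_l$ is not standard. So $a\in A_i$ and $a_l>0$ imply $a-e_l\in A_{i-1}$. Hence
$$i|A_i|=\sum_{l=1}^q\sum_{a\in A_i}a_l\le\sum_{l=1}^q\sum_{b\in A_{i-1}}(b_l+1)=(i-1+q)|A_{i-1}|.\qquad∎$$

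Now let $Y\subset C(\Omega;\mathbb F)$ be spanned by $1$ and $N$ further functions. Applying the lemma to $Y|_S$, we get, for every $S\subset\Omega$ and all $k,j\ge0$,
$$\dim Y^{k+j}|_S\le\beta_{k,j}\dim Y^k|_S,\tag{10}$$
where
$$\beta_{k,j}=\prod_{i=k+1}^{k+j}\Big(1+\frac Ni\Big)=\frac{\binom{N+k+j}{N}}{\binom{N+k}{N}}=\prod_{l=1}^N\Big(1+\frac j{k+l}\Big).\tag{11}$$
Thus Theorem 2 applies to the triple $(Y^j,Y^k,Y^{k+j})$ with $\beta=\beta_{k,j}$. Here $\Omega_U=\Omega$, because $1\in Y^k$.

## 4. Proof of Theorem 1

Let $X$ be a real space of dimension at most $N$, and let $Y$ be the span of $X$ and $1$. Put $R=\tau+\sqrt{\tau^2-1}$. Then
$$R^2=1+\frac1\alpha,\qquad B(\tau)=(1+\alpha)R^{2\alpha},\qquad T_j(\tau)\ge\frac{R^j}2.$$
We will choose $k$ just beyond $\alpha N$, where the growth factor $1+N/k$ falls below $R^2$. Set
$$\sigma=\sqrt{N\alpha(1+\alpha)},\qquad k=\lfloor\alpha N+\sigma\rfloor,\qquad j=\lceil2(\sigma+1+\alpha)\rceil,\qquad n=k+j.$$

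**The norming constant.** For $i\ge k+1$,
$$1+\frac Ni\le1+\frac N{\alpha N+\sigma}=R^2\Big(1-\frac{\sigma}{(1+\alpha)(\alpha N+\sigma)}\Big)=R^2\Big(1-\frac1{\sigma+1+\alpha}\Big).$$
By (11) and the choice of $j$, we get $\beta_{k,j}\le e^{-2}R^{2j}$.

Apply Theorem 2 to $(Y^j,Y^k,Y^n)$ with $D=\binom{N+n}N$ and $m=3D$. Since $e^2>6$, the factor in (3) is at most
$$\tfrac32\beta_{k,j}<\tfrac14R^{2j}\le T_j(\tau)^2.$$
Let $Z$ be the resulting set, and let $f\in X$ satisfy $\|f\|_Z\le1$. Then $T_j(f)\in Y^j$ and $\|T_j(f)\|_Z\le1$, so $\|T_j(f)\|_\Omega<T_j(\tau)$. Since $|T_j(s)|\ge T_j(\tau)$ for real $s$ with $|s|\ge\tau$, it follows that $\|f\|_\Omega<\tau$. By homogeneity, $Z$ is a norming set for $X$ with constant $\tau$.

**The number of points.** We have $|Z|\le3D$ and $n\le\alpha N+3\sigma+2\alpha+3$. The binomial theorem gives
$$\binom{N+n}N\Big(\frac1{1+\alpha}\Big)^N\Big(\frac\alpha{1+\alpha}\Big)^n\le1.$$
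Hence
$$D\le(1+\alpha)^NR^{2n}\le B(\tau)^NR^{2(3\sigma+2\alpha+3)}.\tag{12}$$

For the first bound, use $R^{2\alpha}\le B(\tau)$ and $R\le2\tau$. Since
$$\frac{3\sigma+2\alpha+3}{\alpha}=3R\sqrt N+3R^2-1\le(\sqrt N+4\tau)^2-N,$$
inequality (12) gives $D\le B(\tau)^{(\sqrt N+4\tau)^2}$.

For the second bound, note that $\sigma=\sqrt N/(R-R^{-1})$ and $2\log R\le R-R^{-1}$. Thus $R^{2\sigma}\le e^{\sqrt N}$. Also $R^{2\alpha}=(1+1/\alpha)^\alpha\le e$. So (12) gives
$$3D\le3e^2R^6e^{3\sqrt N}B(\tau)^N\le23\,(2\tau)^6e^{3\sqrt N}B(\tau)^N.$$

**The complex case.** Let $X$ have complex dimension at most $N$. The functions $(x,\zeta)\mapsto\operatorname{Re}(\zeta f(x))$, $f\in X$, form a real space of dimension at most $2N$ on $\Omega\times\{\zeta\in\mathbb C:|\zeta|=1\}$. Each has uniform norm $\|f\|_\Omega$. The projection to $\Omega$ of a norming set for this space is a norming set for $X$ with the same constant. ∎

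## 5. Proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* Take $Y=\mathcal P_1(K)$. Then $Y^i=\mathcal P_i(K)$, and (10) and (11) hold with $N=d$.

*Part 1.* Let $k=\lfloor\delta n\rfloor$ and $D=\dim Y^{n+k}$. By (10) and the last expression in (11),
$$\beta_{k,n}\le(1+1/\delta)^d,\qquad D\le\beta_{n,k}\dim Y^n\le(1+\delta)^d\dim Y^n.$$
Apply Theorem 2 to $(Y^n,Y^k,Y^{n+k})$ with $m=\lfloor(1+\delta)D\rfloor$. Then $m\le(1+\delta)^{d+1}\dim Y^n$. Since $m+1-D\ge\delta D$, the factor in (3) is at most
$$\beta_{k,n}\frac{m+1}{m+1-D}\le(1+1/\delta)^{d+1}.$$

*Part 2.* Write $m+1-n=a+b$ with positive integers $a,b\ge(m-n)/2$. Apply Theorem 2 to $(Y^n,Y^{a-1},Y^{n+a-1})$ with $D=n+a$ and $\beta=1+n/a$. The factor in (3) equals
$$\Big(1+\frac na\Big)\Big(1+\frac nb\Big)\le\Big(\frac{m+n}{m-n}\Big)^2.$$

*Part 3.* Let $j=\lceil2d/\sqrt\varepsilon\,\rceil\le3d/\sqrt\varepsilon$. Apply Part 1 with $\delta=1$ and degree $jn$. It gives a norming set $Z$ for $\mathcal P_{jn}(K)$ with constant $2^{(d+1)/2}$ and
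$$|Z|\le2^{d+1}\binom{jn+d}d\le2\Big(\frac{2e(jn+d)}d\Big)^d\le2\Big(\frac{22n}{\sqrt\varepsilon}\Big)^d.$$
Since $\cosh\sqrt\varepsilon\le1+\varepsilon$, we have
$$T_j(1+\varepsilon)\ge\cosh(j\sqrt\varepsilon)\ge e^{2d}/2>2^{(d+1)/2}.$$
For a real polynomial $p$ of degree at most $n$, we apply the norming inequality to $T_j(p)$ as in Section 4 and obtain $\|p\|_K\le(1+\varepsilon)\|p\|_Z$. For complex $p$, apply this to the real polynomials $\operatorname{Re}(\zeta p)$ with $|\zeta|=1$. ∎

*Proof of Corollary 4.* We use Petridis's device [Pe] of minimizing a growth ratio. Choose a nonzero subspace $U\subset V$ that minimizes $\beta=\dim XU/\dim U$. The minimum exists because the ratio takes finitely many values. Clearly $\beta\le\dim XV/\dim V$.

By the assumption on zero sets, $\Omega_U=\Omega$, and multiplication by a nonzero $f\in X$ is injective on $U$. In particular $\beta\ge1$.

Given a finite set $S$, let $U_0$ be the subspace of $U$ vanishing on $S$. Then $XU_0$ vanishes on $S$, and $\dim XU_0\ge\beta\dim U_0$ by minimality. Therefore
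$$\dim(XU)|_S\le\dim XU-\dim XU_0\le\beta(\dim U-\dim U_0)=\beta\dim U|_S.$$
Apply Theorem 2 with $W=XU$, $D=\dim XV$ and $m=2D$. ∎

## 6. Comparisons and lower bounds

**Comparison with Barvinok's bound.** Let $H(s)=(1+s)\log(1+s)-s\log s$. This function is increasing and strictly concave, with $H(0)=0$ and $H'(s)=\log(1+1/s)$. We have $B(\tau)=e^{H(\alpha)}$.

By Stirling's formula, the best choice of $k$ in (1) gives $B_0(\tau)=e^{H(a)}$, where $a>0$ solves $H(a)=2a\log R$. Since
$$H'(\alpha)=2\log R=H(a)/a>H'(a),$$
we get $\alpha<a$. Hence $B(\tau)<B_0(\tau)$ for every $\tau>1$.

The first two rows of the table follow from these values:

- At $\tau=2$, we have $\alpha\approx0.07735$ and $a\approx0.2159$.
- As $\tau=1+\varepsilon\to1$, we have $\alpha\sim1/\sqrt{8\varepsilon}$ and $a\sim\log(1/\varepsilon)/\sqrt{32\varepsilon}$.
- As $\tau\to\infty$, we have $\alpha\sim1/(4\tau^2)$ and $a\sim e/(4\tau^2)$.

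**The base is optimal within a factor $e/2$.** We recall the standard lower bound. Take the linear functions on the sphere $S^{N-1}$, $N\ge2$, and put $\rho=\sqrt{1-\tau^{-2}}$. If $Z$ is norming with constant $\tau$, then the double caps $\{v:|\langle v,z\rangle|\ge1/\tau\}$, $z\in Z$, cover the sphere. Each has normalized measure
$$\frac{\int_0^\rho r^{N-2}(1-r^2)^{-1/2}\,dr}{\int_0^1r^{N-2}(1-r^2)^{-1/2}\,dr}\le\rho^{N-1},$$
as the substitution $r=\rho s$ in the numerator shows. So $m_{\mathbb R}(N,\tau)\ge\rho^{-(N-1)}$.

On the other hand, Jensen's inequality gives
$$H(\alpha)=\int_\alpha^{\alpha+1}(1+\log s)\,ds\le1+\log\big(\alpha+\tfrac12\big).$$
Since $\alpha+\frac12=1/(2\rho)$, this says $B(\tau)\le(e/2)\rho^{-1}$.

**Spherical codes and perturbed identity matrices.** Let $A$ be an $M\times M$ matrix over $\mathbb F$ of rank at most $N$. Suppose that its diagonal entries equal $1$ and its other entries have modulus less than $1/\tau$. A norming set with constant $\tau$ for the row space must contain all $M$ coordinates. Hence
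$$M\le m_{\mathbb F}(N,\tau).\tag{13}$$
Applied to Gram matrices, this gives the connection with spherical codes stated in Section 1.

It also shows that the Kabatiansky–Levenshtein bound $M\le B(\tau)^{N+o(N)}$ holds for all such real matrices, without symmetry or positive semidefiniteness. Removing the factor $\log\tau$ from our exponent would remove the logarithm from Alon's rank bound [Al], which is a well-known open problem.

**The constant in Theorem 2 is attained.** Let $\dim X=N$, and take $U=X$ and $W=X^2$. By Lemma 6 we may use $\beta=(N+1)/2$ and $D=N(N+1)/2$. All elements of $X$ vanish outside $\Omega_U$. For $N=6$ and $m=125$, the factor in (3) is $(441-21)/105=4$. So every 6-dimensional complex space has a norming set of at most 125 points with constant 2.

No smaller constant is possible. Let $\omega=e^{2\pi i/3}$, and consider Mitchell's classical configuration of $45+81=126$ unit vectors in $\mathbb C^6$:
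$$\frac{e_a-\omega^ce_b}{\sqrt2}\quad(a<b,\ c\in\mathbb Z/3),\qquad\frac{(1,\omega^{c_2},\dots,\omega^{c_6})}{\sqrt6}\quad\Big(c_l\in\mathbb Z/3,\ \sum_lc_l=0\Big).$$
A vector of the first kind has inner product of modulus $0$ or $1/2$ with every other vector. For two distinct vectors of the second kind, the multiplicities of $1,\omega,\omega^2$ among the coordinate ratios are a permutation of $(4,1,1)$, $(3,3,0)$ or $(2,2,2)$. So their inner product also has modulus $0$ or $1/2$. By the argument for (13), any constant $\tau<2$ requires all 126 points.

**Part 2 of Theorem 3 is optimal within a factor 3 for all $m>n$.** Let $K$ be the set of $(m+1)$-st roots of unity. A set of at most $m$ points omits one of them, and by rotation we may assume it omits $1$. The polynomial $p(z)=1+z+\dots+z^n$ satisfies $p(1)=n+1$. At every other point of $K$,
$$|p(z)|=|z^{n+1}+\dots+z^m|\le m-n.$$
So the norming constant is at least
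$$\max\Big\{1,\frac{n+1}{m-n}\Big\}\ge\frac13\cdot\frac{m+n}{m-n}.$$
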